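\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Out}{\mathcal{O}}

\title{Quantum and Non-Signaling Locality of Maximal Independent Set\\ via Hidden Contractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the distributed maximal independent set (MIS) problem, the nodes of an $n$-node network must select an MIS of the network in as few rounds as possible. The classical algorithms of Luby and of Alon, Babai, and Itai take $O(\log n)$ rounds, and Khoury and Schild recently proved that classical algorithms need $\Omega(\log n/\log\log n)$. For quantum algorithms, the best lower bound we know of is $\Omega(\sqrt{\log n/\log\log n})$, which leaves room for a nearly quadratic speedup.

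\medskip

We rule out such a speedup. MIS requires $\Omega(\log n/\log\log n)$ rounds even with quantum messages and shared entanglement, and more generally in the non-signaling model. We also show that maximal matching in hypergraphs of rank $f$ requires $\Omega(\sqrt{f\log n}/\log\log n)$ rounds, for $f$ between a large multiple of $\log\log n$ and $\log n$. To our knowledge, this second bound is new for classical algorithms too.

\medskip

Both results come from hypergraphs that resemble the Matching-Contractors of Assadi, Bernstein, Langley, Lau, and Wang. We build a hypergraph with a large planted matching, all of whose other hyperedges are covered by few vertices, and in which every planted hyperedge is locally indistinguishable from many hyperedges that intersect it.
\end{abstract}

\section{Introduction}

This paper concerns the \textbf{maximal independent set (MIS)} problem in the LOCAL model~\cite{Lin92}. The input graph is also the communication network. In each round, every node may send a message of any length to each neighbor. At the end every node decides whether to join the output, which must be an independent set that no further node can join.

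MIS is a basic symmetry-breaking task, and maximal matching and $(\Delta+1)$-coloring both reduce to it. It has been known since 1986 that $O(\log n)$ rounds suffice with high probability~\cite{Lub86,ABI86}. In 2004, Kuhn, Moscibroda, and Wattenhofer proved a lower bound of $\Omega(\sqrt{\log n/\log\log n})$~\cite{KMW16}. Two decades later, Khoury and Schild raised it to $\Omega(\sqrt{\log n})$~\cite{KS25} and then to $\Omega(\log n/\log\log n)$~\cite{KS26}.

Our focus is the \emph{quantum-LOCAL} model, in which nodes exchange qubits and may start from a shared entangled state. A central question about this model is whether it speeds up any of the standard local problems. For MIS, the recent lower bounds do not answer the question. They are proved by round elimination, and there are problems for which round elimination gives a super-constant classical lower bound although $O(1)$ quantum rounds suffice~\cite{BBC25}. To our knowledge, the best quantum lower bound for MIS is still that of~\cite{KMW16}. So can a quantum network find an MIS in about $\sqrt{\log n}$ rounds?

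\subsection{Our Contributions}

We show that it cannot. All our lower bounds hold in the \emph{non-signaling} model~\cite{GKM09}, which assumes only that information travels at most one hop per round. This model includes quantum-LOCAL with shared entanglement.

\begin{result}\label{res:mis}
Every non-signaling algorithm for MIS needs $\Omega(\log n/\log\log n)$ rounds, even to succeed with probability more than $n^{-1/25}$.
\end{result}

This determines the quantum round complexity of MIS, as a function of $n$, up to a factor of $O(\log\log n)$. The round bound for classical algorithms is due to~\cite{KS26}. Our contribution is the bound in the stronger models, and its proof is different from theirs. We do not remove the last $\log\log n$ factor, which is open in the classical model as well.

\subsubsection*{Maximal Matching in Hypergraphs of Small Rank}

Our hard graphs are line graphs of hypergraphs, and we can trade the rank of the hypergraph against the number of rounds.

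\begin{result}\label{res:hyper}
There is a constant $C$ such that, for $C\log\log n\le f\le\log n$, every non-signaling algorithm for maximal matching in hypergraphs of rank at most $f$ needs $\Omega(\sqrt{f\log n}/\log\log n)$ rounds.
\end{result}

The best earlier bound we know for randomized classical algorithms is $\Omega(\sqrt{\log n})$, inherited from rank two~\cite{KS25}. Result~\ref{res:hyper} improves it for all $f=\omega((\log\log n)^2)$. It gives nothing new for matchings in graphs.

\subsubsection*{A Tight Bound for Almost-Maximal Independent Sets}

Many MIS algorithms are analyzed through a per-node guarantee~\cite{Gha16,BCGS17}: the output is independent, and each node is \emph{dominated} (it or a neighbor is selected) with probability at least $p$. For this task the bounds match.

\begin{result}\label{res:almost}
For every constant $p\in(0,1)$, finding an independent set that dominates each node with probability at least $p$ takes $\Theta(\log n/\log\log n)$ rounds in each of the randomized, quantum, and non-signaling models.
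\end{result}

The upper bound in Result~\ref{res:almost} is from~\cite{BCGS17}.

\subsection{Previous Work}

A related construction appears in the work of Assadi, Bernstein, Langley, Lau, and Wang~\cite{ABL25} on streaming load-balancing, which builds on~\cite{GKK12}. Their $\alpha$-\emph{Matching-Contractor} is a bipartite graph decomposed into matchings $M_i$, such that deleting $M_i$ leaves its left endpoints with at most $|M_i|/\alpha$ neighbors. Two ideas in that paper have counterparts here.
\begin{itemize}
\item Contraction forces even a weak approximate solution to use many edges of one special matching. A lower bound follows if the algorithm cannot tell which matching is special.
\item Contraction can be produced by naming objects with strings, and defining incidences by restricting the strings to sets of coordinates.
\end{itemize}
In~\cite{ABL25}, the special matching is hidden because another player's input selects it. In our setting the graph itself has to hide it.

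Hiding a planted matching behind isomorphic neighborhoods is the approach of~\cite{KMW16}, as is the use of a hierarchy of levels that an algorithm can uncover only gradually. Gavoille, Kosowski, and Markiewicz~\cite{GKM09} observed that such arguments apply to quantum algorithms; see also~\cite{BCC25}. Khoury and Schild~\cite{KS26} point out that a nearly logarithmic bound needs graphs that are not locally treelike. Their proof uses dense random bipartite graphs to bound the entropy of an algorithm's output within a round elimination argument. Ours uses explicit local automorphisms.

Distributed hypergraph maximal matching was studied in~\cite{FGK17} as a tool for edge coloring. Lower bounds for small degree and rank appear in~\cite{BBKO23}.

Finally, we borrow three standard devices. Attaching a permutation to each edge of a base graph is the voltage construction~\cite{GT77}. Translations over $\F$ that are consistent locally but not globally appear in~\cite{CFI92}. Our base graph comes from a greedy argument in the style of~\cite{ES63}.

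\subsection{Roadmap and Technical Overview}

Section~\ref{sec:prelim} defines the model. In Section~\ref{sec:hidden}, we define \emph{hidden contractors} and show that they are hard instances. Such a hypergraph has a planted matching $M$, and a small set of vertices covers all its other hyperedges. Thus every maximal matching contains many hyperedges of $M$. However, each hyperedge of $M$ lies in a large family of pairwise intersecting hyperedges with identical surroundings, so an algorithm rarely selects it.

Section~\ref{sec:construction} gives the construction. The graphs of~\cite{KMW16} have degree exponential in the number $T$ of rounds, and girth $\Omega(T)$. This forces $n=2^{\Omega(T^2)}$. We require large girth only of a \emph{skeleton}, whose degree can be as small as $\mathrm{poly}(T)$. The skeleton is a bipartite graph on \emph{cells} and \emph{hubs}. Each cell carries one hyperedge for every $k$-bit string, and the all-zero string is the planted one. A nonzero string is classified by the position $j$ of its last one, and a hub that reads a short window of bits starting at $j$ contracts all such strings.

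The cells at a hub write that window in different bases. Suppose we add a fixed vector to all strings of one cell. To preserve incidences, we must add corresponding vectors at the nearby cells, and this is consistent as long as the skeleton looks like a tree. With each step, the last one of the vector moves forward by less than the window length $m$. So for about $k/m$ steps it stays within the $k$ available positions, and the translation is a symmetry of everything in sight. Taking $m=\Theta(\log T)$ and $k=\Theta(mT)$ gives $n=2^{O(T\log T)}$.

Section~\ref{sec:lb} sets the parameters and derives the three results. Two routine proofs are deferred to Appendix~\ref{sec:deferred}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Logarithms are in base two, and $[k]=\{1,\dots,k\}$. For a string $x$ and a set $S$ of positions, $x_S$ is the restriction of $x$ to $S$. For a set $F$ of nodes in a graph, $N_t(F)$ is the set of nodes within distance $t$ of $F$.

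\paragraph{Hypergraphs.} The \textbf{rank} of a hypergraph is the largest cardinality of a hyperedge, and its \textbf{size} is the number of vertices plus the number of hyperedges. A matching is a set of pairwise disjoint hyperedges. A sub-hypergraph is a set of hyperedges together with all the vertices they contain.

We associate two graphs with a hypergraph. The \textbf{line graph} has a node for each hyperedge and joins intersecting hyperedges. Its maximal independent sets are exactly the maximal matchings. The \textbf{incidence graph} joins each hyperedge to its vertices, and is the network for hypergraph problems. Its nodes know whether they are vertices or hyperedges, and only the latter can be selected.

\subsection{The Non-Signaling Model}

A \emph{network} is an $n$-node graph together with a bijective assignment of identifiers from $[n]$. For our purposes, an \emph{algorithm} is any map from $n$-node networks to probability distributions over a set $\Out$ of selected nodes.

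\begin{definition}[Non-Signaling]\label{def:ns}
An algorithm has \textbf{locality $T$} if the following holds for all $n$-node networks $G,G'$ and node sets $F$ of $G$ and $F'$ of $G'$. Suppose $\varphi$ is an isomorphism from $G[N_{T+1}(F)]$ to $G'[N_{T+1}(F')]$ that maps $F$ onto $F'$ and preserves identifiers (and node types, if any). Then $\varphi(\Out\cap F)$ on input $G$ has the same distribution as $\Out\cap F'$ on input $G'$.
\end{definition}

Every $T$-round LOCAL or quantum-LOCAL algorithm has locality $T$, even with shared randomness or a shared entangled state that is independent of the input graph~\cite{GKM09}. We use radius $T+1$ so that conventions about the boundary of a neighborhood do not matter. If the model has port numbers, we order the ports by the identifiers of the neighbors. Locality $T$ implies locality $T'$ for all $T'\ge T$.

From now on the identifiers are a uniformly random permutation, and probabilities include this choice. An upper bound on the probability of an event then also holds for some fixed assignment. We use Definition~\ref{def:ns} only through the following statement, proved in Appendix~\ref{app:sym}.

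\begin{proposition}\label{prop:sym}
Let $G$ be a graph, let $F$ and $U\supseteq N_{T+1}(F)$ be node sets, and let $\varphi$ be a type-preserving automorphism of $G[U]$ with $\varphi(F)=F$. For every algorithm of locality $T$, the sets $\Out\cap F$ and $\varphi(\Out\cap F)$ have the same distribution.
\end{proposition}

\section{Hidden Contractors}\label{sec:hidden}

\begin{definition}[Hidden Contractor]\label{def:hidden}
A hypergraph $H$ with a nonempty matching $M$ is an \textbf{$(\alpha,T,K)$-hidden contractor} if it has the following two properties.
\begin{enumerate}
\item \emph{Contraction:} Some set of at most $|M|/\alpha$ vertices meets every hyperedge outside $M$.
\item \emph{Hiding:} Every $e\in M$ belongs to a set $F_e$ of at least $K$ hyperedges that have a common vertex. Moreover, there is a sub-hypergraph $H_e$, containing all hyperedges within distance $T+1$ of $F_e$ in the line graph, such that for every $e'\in F_e$ some automorphism of $H_e$ maps $F_e$ onto itself and $e$ to $e'$.
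\end{enumerate}
\end{definition}

\begin{remark}[Hidden Contractors and Matching-Contractors]
In a Matching-Contractor, every matching of the decomposition has the contraction property, so any of them could turn out to be the special one. Here only $M$ needs to have it. The images of $M$ under the local automorphisms take the place of the other matchings.
\end{remark}

\subsection{Relating Hidden Contractors to Locality}

\begin{lemma}\label{lem:hard}
Let $(H,M)$ be a $(2\alpha,T,K)$-hidden contractor of rank at most $f$. Run an algorithm of locality $T$ on the line graph or the incidence graph of $H$, with any number of isolated nodes added, and let $\Out$ be the set of hyperedges it selects. Then:
\begin{enumerate}
\item With probability at most $2\alpha/K$, the set $\Out$ is a matching of size at least $|M|/\alpha$.
\item If $f\le\alpha$, then with probability at most $2\alpha/K$, the set $\Out$ is a maximal matching.
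\item There is an $e\in M$ such that, with probability at most $f/(2\alpha)+1/K$, the set $\Out$ is a matching and one of its hyperedges intersects $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $e\in M$. Let $U$ be the set of network nodes that represent hyperedges or vertices of $H_e$. In both networks, $U\supseteq N_{T+1}(F_e)$, and every automorphism of $H_e$ is an automorphism of the subgraph induced by $U$. By Proposition~\ref{prop:sym}, the events $\Out\cap F_e=\{e'\}$, for $e'\in F_e$, are equally likely. They are disjoint, so each has probability at most $1/K$. A matching that contains $e$ contains no other member of $F_e$. Hence
\[
\Pr[\Out\text{ is a matching and }e\in\Out]\le 1/K .
\]
Let $Y=|\Out\cap M|$ if $\Out$ is a matching, and $Y=0$ otherwise. Summing over $e\in M$ gives
\begin{equation}\label{eq:Y}
\mathbb{E}[Y]\le |M|/K .
\end{equation}
By contraction, whenever $\Out$ is a matching,
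\begin{equation}\label{eq:rest}
|\Out\setminus M|\le |M|/(2\alpha).
\end{equation}

If $\Out$ is a matching of size at least $|M|/\alpha$, then $Y\ge|M|/(2\alpha)$ by~\eqref{eq:rest}. Part~1 follows from~\eqref{eq:Y} and Markov's inequality.

Every hyperedge intersects at most $f$ members of $M$. A maximal matching intersects all members of $M$, so it has size at least $|M|/f$. Thus Part~2 follows from Part~1.

If $\Out$ is a matching, then by~\eqref{eq:rest} it intersects at most $Y+f|M|/(2\alpha)$ members of $M$. Taking expectations and averaging over $e\in M$ proves Part~3.
\end{proof}

\section{A Construction of Hidden Contractors}\label{sec:construction}

\begin{theorem}[Small Hidden Contractors]\label{thm:construction}
Let $r\ge m\ge2$ and $g,T\ge1$ be integers, let $k:=rg$, and suppose that
\begin{equation}\label{eq:params}
4m(T+2)\le k\le 2^{m-1}.
\end{equation}
Then there is a $\big(2^m/(4k),\,T,\,2^{k/2}\big)$-hidden contractor of rank $r+1$ and size at most $2^{4rg^2}$.
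\end{theorem}

Results~\ref{res:mis} and~\ref{res:almost} use only the case $g=1$, which the reader may keep in mind.

\subsection{Strings and Projections}

Let $\Sigma:=\F^{k+m-1}$. The \textbf{level} $\lev(x)$ of $x\in\Sigma$ is the largest $j$ with $x_j=1$, and $\lev(0):=0$. Hyperedges will be named by strings from the subspace
\[
X:=\{x\in\Sigma\mid\lev(x)\le k\}.
\]

For $j\in[k]$, the \textbf{window} $W_j$ is the set of positions $\{j,\dots,j+m-1\}$. Partition $[k]$ into the $r$ \textbf{classes}
\[
J_c:=\{c,\;c+r,\;\dots,\;c+(g-1)r\},\qquad c\in[r].
\]
Since $r\ge m$, the $g$ windows $W_j$ with $j\in J_c$ are disjoint. Let $S_c$ be their union. We regard $x_{S_c}$ as an element of
\[
R:=(\F^m)^g,
\]
with one \emph{block} for each window. A \textbf{label} is an element of $R$ with no zero block. Let $\Lambda$ be the set of labels and $Q:=|\Lambda|$.

Let $z:=(1,0,\dots,0)\in\F^m$. For every nonzero $t\in\F^m$, fix an invertible matrix $\Gamma_t$ with $\Gamma_tz=t$. For a class $c$ and a label $\lambda=(t_1,\dots,t_g)$, let $P_{c,\lambda}$ be the invertible linear map on $\Sigma$ that applies $\Gamma_{t_i}$ to the $i$-th window of class $c$, for each $i\in[g]$, and leaves the positions outside $S_c$ unchanged. Define the \textbf{projection} $\pi_{c,\lambda}:\Sigma\to R$ by
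\begin{equation}\label{eq:proj}
\pi_{c,\lambda}(x):=(P_{c,\lambda}\,x)_{S_c}+\lambda .
\end{equation}

\begin{observation}\label{obs:slow}
Each of $P_{c,\lambda}$ and $P_{c,\lambda}^{-1}$ increases the level of a string by less than $m$.
\end{observation}

\begin{proof}
Let $\lev(x)=j$. A window that starts after position $j$ is zero and stays zero. Every other window ends by position $j+m-1$. Positions outside the windows do not change.
\end{proof}

The next lemma is our counterpart of the contraction property in~\cite{ABL25}. As the label varies, the zero string is spread over $\Lambda$, while all strings with level in $J_c$ land in a much smaller set.

\begin{lemma}[Contraction of Projections]\label{lem:contract}
For every class $c$ and label $\lambda$, we have $\pi_{c,\lambda}(0)=\lambda$, and $\pi_{c,\lambda}(x)\in R\setminus\Lambda$ whenever $\lev(x)\in J_c$. Moreover,
\[
|R|\le 2Q\qquad\text{and}\qquad|R\setminus\Lambda|\le\frac{2g}{2^m}\cdot Q .
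\]
\end{lemma}

\begin{proof}
The first statement follows from~\eqref{eq:proj}. Suppose $\lev(x)=j$ and $W_j$ is the $i$-th window of class $c$. Then $x_{W_j}=z$, so the $i$-th block of $\pi_{c,\lambda}(x)$ is $\Gamma_{t_i}z+t_i=0$.

By a union bound over the blocks, $|R\setminus\Lambda|\le g2^{-m}|R|$. Since $g\le k\le2^{m-1}$, this is at most $|R|/2$. Hence $|R|\le2Q$, and the second inequality follows.
\end{proof}

\subsection{The Hypergraph}

We connect the projections along a graph of large girth. Its existence is proved in Appendix~\ref{app:skeleton}.

\begin{proposition}[Skeleton]\label{prop:skeleton}
For all integers $r,Q\ge2$ and $\rho\ge1$, there is a bipartite graph $Z$ between a set $B$ of \textbf{cells} and a set $A=A_1\sqcup\dots\sqcup A_r$ of \textbf{hubs} such that:
\begin{enumerate}
\item $|B|=(rQ)^{2\rho+2}$, and $|A_c|=2|B|/Q$ for every $c\in[r]$;
\item every cell has exactly one neighbor in each $A_c$, and every hub has degree at most $Q$;
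\item $Z$ has no cycle of length at most $2\rho+1$.
\end{enumerate}
\end{proposition}

\begin{mdframed}
\textbf{Construction of $(H,M)$.}
\begin{enumerate}
\item Let $Z$ be the skeleton of Proposition~\ref{prop:skeleton} with $\rho:=2T+3$.
\item At each hub $a\in A_c$, give the adjacent cells $b$ distinct labels $\lambda(a,b)\in\Lambda$. Write $P_{a,b}$ and $\pi_{a,b}$ for $P_{c,\lambda(a,b)}$ and $\pi_{c,\lambda(a,b)}$.
\item The vertex set of $H$ is $B\cup(A\times R)$.
\item For each cell $b$ and each $x\in X$, add the hyperedge
\[
e(b,x):=\{b\}\cup\big\{(a,\pi_{a,b}(x))\mid a\text{ is a hub adjacent to }b\big\}.
\]
\item Let $M:=\{e(b,0)\mid b\in B\}$.
\end{enumerate}
\end{mdframed}

Every hyperedge has $r+1$ vertices. Distinct pairs $(b,x)$ give distinct hyperedges, because $\pi_{c,\lambda}(x)$ determines $x_{S_c}$ and the sets $S_c$ cover $[k]$.

\subsection{Analysis}

\begin{claim}[Contraction]\label{clm:cover}
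The set $M$ is a matching, and some set of at most $4k|M|/2^m$ vertices meets every hyperedge outside $M$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:contract}, $e(b,0)$ consists of $b$ and the vertices $(a,\lambda(a,b))$. The labels at each hub are distinct, so $M$ is a matching.

Now let $x\in X$ be nonzero. Then $\lev(x)\in J_c$ for some $c$. If $a$ is the neighbor of $b$ in $A_c$, Lemma~\ref{lem:contract} gives $\pi_{a,b}(x)\notin\Lambda$. Thus $A\times(R\setminus\Lambda)$ meets every hyperedge outside $M$. Its cardinality is at most
\[
r\cdot\frac{2|B|}{Q}\cdot\frac{2g}{2^m}\cdot Q=\frac{4k}{2^m}\cdot|M| .\qedhere
\]
\end{proof}

\begin{claim}[Hiding]\label{clm:hide}
The pair $(H,M)$ has the hiding property with parameters $T$ and $K=2^{k/2}$.
\end{claim}

\begin{proof}
Fix $e=e(b_0,0)\in M$. Define
\[
X_0:=\{u\in\Sigma\mid\lev(u)\le k-m\rho\},\qquad F_e:=\{e(b_0,u)\mid u\in X_0\}.
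\]
By~\eqref{eq:params} we have $m\rho\le k/2$, so $X_0$ is a subspace with at least $2^{k/2}$ elements. The set $F_e$ contains $e$, and all its members contain the vertex $b_0$.

Let $Z_0$ be the subgraph of $Z$ induced by the nodes within distance $\rho$ of $b_0$. It is a tree, since an edge outside a breadth-first search tree would close a cycle of length at most $2\rho+1$. Cells are at even distance from $b_0$ and $\rho$ is odd. Therefore $Z_0$ contains all $r$ edges at each of its cells.

Let $H_e$ consist of the hyperedges $e(b,x)$ with $b$ in $Z_0$ and $x\in X$. If two hyperedges intersect, their cells are equal or share a hub. So a hyperedge within line-graph distance $T+1$ of $F_e$ has its cell within distance $2T+2<\rho$ of $b_0$, and belongs to $H_e$.

Fix $u\in X_0$. We assign a string $u_w\in\Sigma$ to every node $w$ of $Z_0$, so that $u_{b_0}=u$ and
\begin{equation}\label{eq:flat}
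u_a=P_{a,b}\,u_b\qquad\text{for every edge of $Z_0$ between a hub $a$ and a cell $b$.}
\end{equation}
Since $Z_0$ is a tree, we can do this by moving away from $b_0$ and applying $P_{a,b}$ or $P_{a,b}^{-1}$ along each edge. By Observation~\ref{obs:slow}, every node $w$ of $Z_0$ satisfies
\[
\lev(u_w)\le\lev(u)+m\rho\le k .
\]
In particular, $x\mapsto x+u_b$ is a permutation of $X$ for every cell $b$ of $Z_0$.

Define a permutation $\varphi$ of the vertices that correspond to nodes of $Z_0$ by
\[
\varphi(b):=b,\qquad\varphi(a,\sigma):=\big(a,\;\sigma+(u_a)_{S_c}\big)\quad\text{for }a\in A_c,\ \sigma\in R .
\]
For a cell $b$ of $Z_0$ and its neighbor $a\in A_c$, equations~\eqref{eq:proj} and~\eqref{eq:flat} give
\[
\pi_{a,b}(x+u_b)=\pi_{a,b}(x)+(P_{a,b}\,u_b)_{S_c}=\pi_{a,b}(x)+(u_a)_{S_c}.
\]
Hence $\varphi(e(b,x))=e(b,x+u_b)$. So $\varphi$ permutes the hyperedges of $H_e$ and restricts to an automorphism of $H_e$. It maps $e$ to $e(b_0,u)$, and it maps $F_e$ onto itself because $X_0+u=X_0$.
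\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Given Claims~\ref{clm:cover} and~\ref{clm:hide}, only the size remains to be bounded. We have $r\le k\le2^m$ and $Q\le2^{mg}$, so $rQ\le2^{2mg}$. By~\eqref{eq:params},
\[
|B|=(rQ)^{4(T+2)}\le2^{8mg(T+2)}\le2^{2gk}.
\]
There are $2^k|B|$ hyperedges and, since $|R|\le2Q$, at most $(1+4r)|B|$ vertices. The size is therefore at most
\[
(2^k+1+4k)\cdot|B|\le2^{2k}\cdot2^{2gk}\le2^{4gk}=2^{4rg^2}.\qedhere
\]
\end{proof}

\section{Locality of MIS and Hypergraph Matching}\label{sec:lb}

The following theorems are the formal versions of Results~\ref{res:mis}, \ref{res:hyper}, and~\ref{res:almost}.

\begin{theorem}\label{thm:mis}
There is a constant $\gamma>0$ with the following property. For every sufficiently large $\Delta$ and every $n\ge\Delta$, there is an $n$-node graph of maximum degree at most $\Delta$ on which every algorithm of locality at most $\gamma\log\Delta/\log\log\Delta$ outputs an MIS with probability at most $\Delta^{-1/25}$.
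\end{theorem}

Result~\ref{res:mis} is the case $\Delta=n$.

\begin{theorem}\label{thm:hyper}
For every constant $\kappa\ge1$ there are constants $\gamma,C>0$ with the following property. Let $n$ be sufficiently large, and let $f$ be an integer with $C\log\log n\le f\le\log n$. There is a hypergraph of size $n$ and rank at most $f$ on which every algorithm of locality at most $\gamma\sqrt{f\log n}/\log\log n$ outputs a maximal matching with probability at most $2^{-\gamma\sqrt{f\log n}}$. The same holds for outputting a matching whose size is within a factor $\log^\kappa n$ of the maximum.
\end{theorem}

Call an algorithm \textbf{$p$-maximal} if, for every network and every node $v$, with probability at least $p$ its output is an independent set that contains $v$ or a neighbor of $v$.

\begin{theorem}\label{thm:almost}
Every $(1/\log n)$-maximal algorithm has locality $\Omega(\log n/\log\log n)$. For every constant $p<1$, there is a $p$-maximal randomized LOCAL algorithm that takes $O(\log n/\log\log n)$ rounds.
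\end{theorem}

\subsection{Choice of Parameters}

\begin{corollary}\label{cor:params}
Let $\kappa\ge1$ be a constant, let $N$ be sufficiently large, and put $L:=\log N$. For every integer $f$ with $8(\kappa+2)\log L\le f\le L$, there is a $(2L^\kappa,T,K)$-hidden contractor of rank at most $f$ and size at most $N$, where
\[
T=\Omega\big(\sqrt{fL}/\log L\big)\qquad\text{and}\qquad K=2^{\sqrt{fL}/24}.
\]
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:construction} with
\[
m:=\big\lceil\log(8L^{\kappa+1})\big\rceil,\quad r:=\lfloor f/4\rfloor,\quad g:=\big\lfloor\sqrt{L/(4r)}\big\rfloor,\quad k:=rg,\quad T:=\lfloor k/(4m)\rfloor-2 .
\]
For large $N$ we have $m\le(\kappa+2)\log L\le f/8\le r$. Since $4r\le L$, we have $g\ge1$, and hence $g\ge\frac12\sqrt{L/(4r)}$. It follows that
\[
\frac{\sqrt{fL}}{12}\le\frac{\sqrt{rL}}{4}\le k\le\frac{\sqrt{rL}}{2}\le L\le2^{m-1}.
\]
Thus $T=\Omega(\sqrt{fL}/\log L)$, which is at least $1$ for large $N$, and~\eqref{eq:params} holds. The resulting hypergraph has rank $r+1\le f$ and size at most $2^{4rg^2}\le N$. Finally, $2^m/(4k)\ge2L^\kappa$ and $2^{k/2}\ge K$.
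\end{proof}

\subsection{Proofs of Theorems~\ref{thm:mis}, \ref{thm:hyper}, and~\ref{thm:almost}}

\begin{proof}[Proof of Theorem~\ref{thm:mis}]
Apply Corollary~\ref{cor:params} with $\kappa=1$, $N=\Delta$, and $f=\lfloor L\rfloor$. Then $T=\Omega(\log\Delta/\log\log\Delta)$ and $K\ge2^{(L-1)/24}$. The line graph of the hypergraph has at most $\Delta$ nodes. Add isolated nodes until it has $n$. The hyperedges in any MIS of this graph form a maximal matching. By Part~2 of Lemma~\ref{lem:hard} with $\alpha=L$, an algorithm of locality $T$ succeeds with probability at most
\[
2L\cdot2^{-(L-1)/24}\le\Delta^{-1/25}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $C:=8(\kappa+2)$. Apply Corollary~\ref{cor:params} with $N=n$, and add isolated vertices until the size is $n$. Put $\alpha:=L^\kappa\ge f$. A matching within a factor $\alpha$ of the maximum has at least $|M|/\alpha$ hyperedges. By Parts~1 and~2 of Lemma~\ref{lem:hard}, an algorithm of locality $T$ solves either task with probability at most $2L^\kappa\cdot2^{-\sqrt{fL}/24}$. For large $n$, this is at most $2^{-\sqrt{fL}/25}$.
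\end{proof}

The upper bound in Theorem~\ref{thm:almost} is the case $\Delta=n$ of the following known result.

\begin{proposition}[\cite{BCGS17}]
For every constant $\delta>0$, there is a randomized LOCAL algorithm that runs in $O(\log\Delta/\log\log\Delta)$ rounds on graphs of maximum degree at most $\Delta$ and outputs an independent set. For each node $v$, the probability that neither $v$ nor a neighbor of $v$ is in this set is at most $\delta$.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:almost}]
Apply Corollary~\ref{cor:params} with $\kappa=2$, $N=n$, and $f=\lfloor L\rfloor$, so that $T=\Omega(\log n/\log\log n)$. Pad the line graph to $n$ nodes and consider an algorithm of locality $T$. By Part~3 of Lemma~\ref{lem:hard} with $\alpha=L^2$, there is a node for which the output is independent and dominates it with probability at most
\[
\frac{L}{2L^2}+\frac1K<\frac1{\log n}.
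\]
The same bound holds for some fixed assignment of identifiers, so the algorithm is not $(1/\log n)$-maximal.
\end{proof}

\appendix

\section{Deferred Proofs}\label{sec:deferred}

\subsection{Proof of Proposition~\ref{prop:sym}}\label{app:sym}

\begin{proof}
Every path of length at most $T+1$ that starts in $F$ lies in $U$. So $N_{T+1}(F)$ is the same set in $G$ and in $G[U]$, and $\varphi$ maps it onto itself. Extend $\varphi$ to a permutation of all nodes by the identity outside $U$.

Given an assignment $\iota$ of identifiers, let $\iota':=\iota\circ\varphi^{-1}$. On $N_{T+1}(F)$, the map $\varphi$ is an identifier-preserving isomorphism from the network $(G,\iota)$ to the network $(G,\iota')$. By Definition~\ref{def:ns}, the set $\varphi(\Out\cap F)$ under $\iota$ is distributed as $\Out\cap F$ under $\iota'$. If $\iota$ is uniformly random, then so is $\iota'$. Averaging over $\iota$ completes the proof.
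\end{proof}

\subsection{Proof of Proposition~\ref{prop:skeleton}}\label{app:skeleton}

\begin{proof}
Start with $h:=2r(rQ)^{2\rho+1}$ hubs in each $A_c$ and no cells. We add $hQ/2=(rQ)^{2\rho+2}$ cells one at a time, maintaining Properties~2 and~3.

Suppose fewer than $hQ/2$ cells have been added. Then each $A_c$ has more than $h/2$ hubs of degree less than $Q$. All degrees are at most $rQ$, so a ball of radius $2\rho$ contains at most $(rQ)^{2\rho+1}=h/(2r)$ nodes. For $c=1,\dots,r$ in turn, choose a hub $a_c\in A_c$ of degree less than $Q$ at distance more than $2\rho$ from each of $a_1,\dots,a_{c-1}$. Such a hub exists, because the distance condition excludes fewer than $h/2$ hubs.

Add a cell adjacent to $a_1,\dots,a_r$. Every new cycle passes through this cell and contains an old path between two of the chosen hubs. Its length is therefore more than $2\rho+2$.
\end{proof}

\end{document}
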